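\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\let\div\relax
\DeclareMathOperator{\div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathcal L}
\newcommand{\DD}{\mathcal D}
\newcommand{\KK}{\mathcal K}
\newcommand{\II}{\mathcal I}
\newcommand{\e}{\epsilon}
\newcommand{\ee}{\mathbf e}
\newcommand{\mm}{\mathsf m}
\newcommand{\cc}{\mathsf c}
\newcommand{\kk}{\mathsf k}
\newcommand{\dd}{\,\mathrm d}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

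\begin{document}
\title{Sharp non-uniqueness for the magneto-hydrodynamic equations\\
at both Ladyzhenskaya--Prodi--Serrin endpoints}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that any two mean-free strong solutions of the viscous and resistive magneto-hydrodynamic (MHD) system on $\T^3$ can be joined by a weak solution in $L^p_tL^q_x$ whenever $\frac2p+\frac1q>1$. They can also be joined by a weak solution in $C_tH^{1/2-\eta}_x$, for any $\eta>0$. The first result extends the strong non-uniqueness theorem of Nie and Ye, which is the case $q=\infty$, to a range that contains $L^p_{t,x}$ for all $p<3$. The second shows that every $L^3$ datum has infinitely many weak solutions in $C_tL^q_x$ for each $q<3$. This is optimal, since uniqueness holds in $C_tL^3_x$.
\end{abstract}

\section{Introduction}
The MHD equations describe a conducting incompressible fluid together with the magnetic field that it carries. We study them on $\T^3=\R^3/\mathbb Z^3$:
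\begin{equation}\label{mhd}
\left\{\begin{aligned}
&\partial_tv-\Delta v+\div(v\otimes v-b\otimes b)+\nabla\Pi=0,\\
&\partial_tb-\Delta b+\div(v\otimes b-b\otimes v)=0,\\
&\div v=\div b=0.
\end{aligned}\right.
\end{equation}
The unknowns are the velocity $v$, the magnetic field $b$ and the pressure $\Pi$. Our conventions are $(u\otimes w)_{ji}=u_jw_i$ and $(\div M)_i=\partial_jM_{ji}$. All initial data are divergence-free and mean-free.

\begin{defn}
A divergence-free pair $(v,b)\in L^2([0,T]\times\T^3)$ is a \emph{weak solution} with datum $(v_0,b_0)\in L^2$ if, for every divergence-free $\varphi\in C_c^\infty([0,T)\times\T^3)$,
\begin{align*}
\iint v\cdot(\partial_t+\Delta)\varphi+(v\otimes v-b\otimes b):\nabla\varphi&=-\int v_0\cdot\varphi(0),\\
\iint b\cdot(\partial_t+\Delta)\varphi+(v\otimes b-b\otimes v):\nabla\varphi&=-\int b_0\cdot\varphi(0).
\end{align*}
It is a \emph{Leray--Hopf} solution if it also lies in $L^\infty_tL^2_x\cap L^2_tH^1_x$ and obeys the energy inequality.
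\end{defn}

Testing with Fourier modes shows that a weak solution is continuous in time with values in distributions and satisfies Duhamel's formula. In particular, weak solutions can be concatenated in time. Leray--Hopf solutions exist for all $L^2$ data \cite{ST}. Uniqueness is guaranteed by the Ladyzhenskaya--Prodi--Serrin condition.

\begin{prop}[\cite{CL,NY}]\label{LPS}
Weak solutions of \eqref{mhd} are unique in $L^p_tL^q_x$ if $\frac2p+\frac3q\le1$ and $p<\infty$. They are also unique in $C_tL^3_x$.
\end{prop}

The critical line has two endpoints, $L^2_tL^\infty_x$ and $C_tL^3_x$. Following \cite{CL}, one speaks of \emph{weak} non-uniqueness in a class if some solution in the class is non-unique, and of \emph{strong} non-uniqueness if all of them are. Cheskidov and Luo \cite{CL} showed that the first endpoint is sharp for the Navier--Stokes equations. Nie and Ye \cite{NY} proved strong non-uniqueness for \eqref{mhd} in $L^p_tL^\infty_x$, $p<2$, by joining two arbitrary strong solutions in $L^p_tL^\infty_x\cap L^1_tC^{1-\eta}_x$. This leaves the following question.

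\medskip
\emph{Can a smooth solution of \eqref{mhd} lose uniqueness in $L^p_tL^q_x$ with both exponents well above $2$? In particular, can it do so in $C_tL^q_x$ for every $q<3$?}
\medskip

To our knowledge, all previous constructions from smooth data stay close to $p=2$ or to $q=2$.

Near $q=2$, Buckmaster and Vicol \cite{BV} obtained non-unique Navier--Stokes solutions in $C_tH^\eta_x$ for a small $\eta>0$, and Buckmaster, Colombo and Vicol \cite{BCV} joined strong solutions in that class. Nguyen and Wang \cite{NW} recently reached $C_tL^q_x$ with the explicit exponent $q=2+\frac5{35999}$. For \eqref{mhd}, non-uniqueness in $C_tL^2_x$ is due to Miao and Ye \cite{MY}; see also \cite{CZZ,LZZ1}, and \cite{LZZ2} for stronger dissipation. For the two-dimensional Navier--Stokes equations the time-uniform endpoint is $C_tL^2_x$, and it is known to be sharp \cite{CL2}.

Near $p=2$, Cheskidov, Dai and Palasek \cite{CDP} built on \cite{CP} to construct an inverse cascade for the Navier--Stokes equations. It gives non-uniqueness in $L^{2,\infty}_tL^\infty_x\cap L^2_tL^q_x$ for all $q<\infty$. Dai \cite{Dai} proved the same for \eqref{mhd}, and Miao, Nie and Ye \cite{MNY} treated $L^2_tL^q_x$ for the planar MHD system.

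A different group of results concerns rough solutions or singular data. Non-uniqueness of mild Navier--Stokes solutions in critical Besov spaces is studied in \cite{Fujii}. Non-unique Leray--Hopf solutions of the unforced Navier--Stokes equations on $\R^3$ were constructed in \cite{HWY,HQSZ}. The latter give weak non-uniqueness up to the critical line, but for special data outside $L^3$. By weak--strong uniqueness, such solutions cannot branch off a smooth flow.

We answer the question affirmatively.

\begin{thm}[Sharp and strong non-uniqueness]\label{t:non}
Let $T>0$ and $1\le p,q\le\infty$.
\begin{itemize}
\item[(1)] Assume that
\[
\tfrac2p+\tfrac1q>1,\qquad\text{or that}\qquad q<3\ \text{ and }\ \tfrac2p+\tfrac3q\ge\tfrac32 .
\]
Then every weak solution of \eqref{mhd} in $L^p(0,T;L^q)$ shares its datum with infinitely many weak solutions in the same class.
\item[(2)] Let $q<3$. Every datum in $L^3$ has infinitely many weak solutions in $C([0,T];L^q)$. So does the datum of any weak solution in this class that belongs to $L^3$ at one time $t_0<T$.
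\item[(3)] Let $0<\eta<\frac12$. Every datum in $H^{1/2}$ has infinitely many weak solutions in $C([0,T];H^{1/2-\eta})$.
\end{itemize}
The solutions obtained have non-trivial magnetic field and are not Leray--Hopf solutions.
\end{thm}

Theorem \ref{t:non} follows from our main result, a gluing theorem.

\begin{thm}\label{t:main}
Let $(v^{(j)},b^{(j)})\in C([0,T];H^3)$, $j=1,2$, be mean-free solutions of \eqref{mhd}. Let $0<T_1<T_2<T$ and $0<\eta<\frac12$, and let $\mathcal X$ be either of the spaces
\begin{itemize}
\item[(a)] $L^p(0,T;L^q)\cap L^1(0,T;C^{1-\eta})$, where $1\le p,q\le\infty$ and $\frac2p+\frac1q>1$;
\item[(b)] $C([0,T];H^{1/2-\eta})$.
\end{itemize}
Then some weak solution $(v,b)\in\mathcal X$ equals $(v^{(1)},b^{(1)})$ on $[0,T_1]$ and $(v^{(2)},b^{(2)})$ on $[T_2,T]$.
\end{thm}

\begin{rem}
For $q=\infty$, Theorem \ref{t:non}(1) and Theorem \ref{t:main}(a) are the two theorems of \cite{NY}. For $1<q<\infty$ they allow every $p<\frac{2q}{q-1}$, compared with $p=2$ in \cite{Dai}. We do not claim the Type~I bound, or the smoothness away from one time, that are proved there. By Proposition \ref{LPS}, the exponents $3$ and $\frac12$ in Theorem \ref{t:non}(2) and (3) are optimal.
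\end{rem}

\begin{rem}\label{r:L4}
Strong non-uniqueness cannot hold in the whole range $\frac2p+\frac3q>1$. Indeed, for a weak solution in $L^4_{t,x}$ the nonlinear terms lie in $L^2_tH^{-1}_x$. Linear theory then gives the energy equality, so the zero datum has only the zero solution (compare \cite{Galdi}). Since $L^p_tL^\infty_x\cap L^\infty_tL^q_x\subset L^{p+q}_{t,x}$, the two endpoints must in general be approached by different solutions.
\end{rem}

We close with two questions that the method leaves open.
\begin{itemize}
\item[(1)] Our building blocks need a magnetic field, and they need viscosity and resistivity to be equal. Does Theorem \ref{t:main} hold for the Navier--Stokes equations?
\item[(2)] Does strong non-uniqueness hold in $L^p_{t,x}$ for $3\le p<4$?
\end{itemize}

\section{Outline of the proof}
We use the Els\"asser variables $z=(z^+,z^-)=(v+b,v-b)$. Put $\LL=\partial_t-\Delta$ and
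\[
Q(z)=z^-\otimes z^+,\qquad Q(z,w)=z^-\otimes w^++w^-\otimes z^+,\qquad \DD M=(\div M,\div M^{\mathsf T}).
\]
With $\PP$ the Leray projector, \eqref{mhd} becomes
\begin{equation}\label{els}
\LL z+\PP\DD Q(z)=0 .
\end{equation}

The construction has two parts. The first is a cascade of thin layers (Section \ref{s:cascade}). In each layer, one Els\"asser field is a shear and the other is tangent to the layer, so the equations are linear even though the fields are large. The shear disperses the tangential field, as in Taylor's work \cite{Taylor}, and what is left over from many layers forms the initial state of a larger layer. Up to small powers of $L$, there are $L^{-2}$ layers of size $L$, each of amplitude $L^{-1}$. If they act simultaneously, their $L^p_tL^q_x$ norm is about $L^{2/p+1/q-1}$. If they act one after another, their $L^\infty_tL^q_x$ norm is about $L^{3/q-1}$. This explains the two ranges in Theorem \ref{t:main}. A complete cascade, which we call an \emph{actuator}, is a compactly supported approximate solution that exerts a stress with prescribed integral.

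The layers have large Reynolds number, so their errors cannot be removed by a stability argument. In the second part (Sections \ref{s:pert}--\ref{s:ver}) we use smaller actuators to cancel the local averages of the interaction between a cascade and the corrector. Diffusion controls what remains, and a fixed point argument gives an exact solution.

Several of the ideas have precedents. Replacing a force by finer forces goes back to Shnirelman \cite{Sh}, and viscous inverse cascades with a corrector appear in \cite{CDP,Dai}. Control through local averages is familiar from data assimilation \cite{AOT}. Pointwise majorants and Kato norms are classical tools \cite{LR,CZ}. The passage from gluing to non-uniqueness follows \cite{BCV,NY}, and the shrinking time intervals of Section \ref{ss:glue} follow \cite{LeRo}.

\subsection{Parameters and the main proposition}
Fix $0<\theta\le10^{-3}$ and set
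\begin{equation}\label{par}
\gamma=\theta^5,\qquad\beta=1+\theta+3\theta^2 .
\end{equation}
We treat two cases in parallel.
\begin{itemize}
\item[] \emph{Case I.} $X$ is the intersection of $L^3_tL^2_x$ with finitely many spaces $L^p_tL^q_x$ such that $2<p<\infty$, $1\le q<\infty$ and $\frac2p+\frac1q\ge1+12\theta$.
\item[] \emph{Case II.} $X=L^\infty_tL^q_x$, where $q\ge2$ and $\frac3q\ge1+12\theta$.
\end{itemize}
In both cases $X\subset L^2_{t,x}$. In Sections \ref{s:cascade}--\ref{s:ver}, implicit constants depend only on $\theta$ and $X$. All small scales are at most $\ell_*$, which is chosen last, so that their positive powers absorb these constants.

\begin{prop}\label{p:main}
There are $c_0,\ell_*\in(0,1)$ with the following property. Let $0<\ell_0\le\ell_*$, let $\tau\in[\ell_0^{\gamma/2},\frac14]$ be a power of $4$, and let $\sigma_0\in\{\ell_0,\ell_0^{-\gamma}\}$. Suppose that on $\Omega=\T^3\times[0,2\tau]$ a divergence-free pair $U$ and a matrix field $M_0$ satisfy
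\[
\LL U+\PP\DD Q(U)=\PP\DD M_0,\qquad\sqrt\tau\,\|U\|_{L^\infty}\le c_0,\qquad|M_0|\le\sigma_0\mathbf 1_{\{t\le\tau\}} .
\]
Then \eqref{els} has a weak solution $z\in X$ on $\Omega$ with $z(0)=U(0)$ and
\begin{equation}\label{late}
|z-U|\le\sigma_0\ell_0^{3\gamma/2}\qquad\text{for }t\ge\tfrac32\tau .
\end{equation}
If $\sigma_0=\ell_0$, then also $\|z-U\|_X\le\ell_0^\gamma$.
\end{prop}

\subsection{Proof of Theorem \ref{t:main}}\label{ss:glue}
We first join the two solutions $z^{(1)},z^{(2)}$ in $X$. Take a power of four $\tau_0\le\frac14$ with $2\tau_0<T_2-T_1$ and $\sqrt{\tau_0}(\|z^{(1)}\|_{L^\infty}+\|z^{(2)}\|_{L^\infty}+1)\le c_0$. Set
\[
T_*=T_1+2\tau_0,\qquad\tau_j=4^{-j}\tau_0,\qquad I_j=[T_*-2\tau_j,T_*].
\]
Thus $I_{j+1}$ is the last quarter of $I_j$. Let $z_0=z^{(1)}$.

Suppose that $z_j$ is a weak solution on $[0,T_*]$ with $d_j:=\|z_j-z^{(2)}\|_{L^\infty(\T^3\times I_j)}<\infty$. Let $g_j(t)\in[0,1]$ equal $1$ near the left end of $I_j$ and vanish on its second half, with $|g_j'|\lesssim\tau_j^{-1}$. On $I_j$, the pair $U=g_jz_j+(1-g_j)z^{(2)}$ has the stress
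\[
M_0=g_j'\,\mathcal R(z_j-z^{(2)})-g_j(1-g_j)Q(z_j-z^{(2)}),\qquad|M_0|\le C_1(d_j/\tau_j+d_j^2),
\]
where $\mathcal R$ is defined in \eqref{R}. We let $z_{j+1}$ equal $z_j$ before $I_j$, and on $I_j$ we take the solution given by Proposition \ref{p:main}. The parameters are chosen as follows.

Let $\lambda_{j+1}=\lambda_j^{1+\gamma/2}$, with $\lambda_1\le\ell_*$ so small that $5C_1\lambda_1^{\gamma/2}\le1$ and $\tau_j\ge\lambda_j^{\gamma/2}$ for all $j\ge1$. For $j=0$ we use $\sigma_0=\ell_0^{-\gamma}$ with $\ell_0$ very small. Then $d_1\le\ell_0^{\gamma/2}$, so we can ensure that
\begin{equation}\label{ind}
d_j\le1,\qquad C_1(d_j/\tau_j+d_j^2)\le\lambda_j
\end{equation}
for $j=1$. For $j\ge1$ we use $\sigma_0=\ell_0=\lambda_j$. Then $d_{j+1}\le\lambda_j^{1+3\gamma/2}$, which gives \eqref{ind} for $j+1$, and $\|z_{j+1}-z_j\|_X\lesssim\lambda_j^\gamma+d_j$.

Hence $z_j$ converges in $X$ to a weak solution $z$ on $[0,T_*]$. At the left end of $I_j$ we have $|z-z^{(2)}|\le d_j$. Therefore $z(T_*)=z^{(2)}(T_*)$, and we continue $z$ by $z^{(2)}$.

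It remains to choose $X$ and then $\theta$. For (a) we use Case I. If $q<\infty$, we may increase $p$ so that $p>2$, and we include $L^p_tL^q_x$ in $X$. We also include $L^{p'}_tL^{2m}_x$, with $m$ large and $p'>2$ close to $2$. Then $Q(z)\in L^1_tL^m_x$. The operator $e^{t\Delta}\PP\div$ has norm $O(t^{-\frac12-\frac3{2m}})$ from $L^m$ to $L^\infty$, and norm $O(t^{-1+\frac\eta2-\frac3{2m}})$ from $L^m$ to $C^{1-\eta}$. For large $m$, Duhamel's formula gives $z\in L^1_tC^{1-\eta}_x$. It also gives $z\in L^p_tL^\infty_x$ in the remaining case $q=\infty$, $p<2$.

For (b) we use Case II with $\frac3q<1+\frac\eta2$. Then $Q(z)\in L^\infty_tL^{q/2}_x$. The norm of $e^{t\Delta}\PP\div$ from $L^{q/2}$ to $H^{1/2-\eta}$ is $O(t^{\frac\eta2-\frac3q})$, which is integrable. Hence $z\in C_tH^{1/2-\eta}_x$.\qed

\subsection{Proof of Theorem \ref{t:non}}
In each case it suffices to find a weak solution in the required class, with the given datum, that is defined up to some time $t_1\le T$ and is smooth shortly before $t_1$. Indeed, Theorem \ref{t:main} then joins it to the shear flow
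\[
v=Ae^{-4\pi^2t}\sin(2\pi x_1)\,\ee_3,\qquad b=Ae^{-4\pi^2t}\sin(2\pi x_1)\,\ee_2,
\]
which we follow up to time $T$. When $q<3$ we use (b) and the embedding $H^{1/2-\eta}\subset L^q$ for small $\eta$. Different values of $A$ give different solutions, and large values violate the energy inequality.

We recall the classical local theory (see \cite{LR}; the proofs apply unchanged to \eqref{els}). A datum in $L^q$, $3\le q\le\infty$, has a local solution that is bounded in $L^q$ and smooth for positive times. This solution is continuous in $L^3$, and also in $H^{1/2}$ if the datum lies there. This proves (2) and (3), where in the second part of (2) we follow the given solution up to $t_0$.

In (1) with $q\ge3$, we follow the given solution up to a time at which it lies in $L^q$, and then switch to the local solution. In (1) with $q<3$, either hypothesis implies $\frac2p+\frac3q\ge\frac32$. So a Leray--Hopf solution with the given datum lies in $L^p_tL^q_x$. We follow it up to a time at which it lies in $L^6$, and switch there.\qed

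\section{Cascade procedure}\label{s:cascade}
In this section we work on $\R^3\times\R$. We write $x=(x_1,x_h)$ and use the maximum norm for points. The parabolic distance is $d((x,t),(x',t'))=\max(|x-x'|,|t-t'|^{1/2})$, and $B(P,R)$ denotes its closed balls. For $i\ne k$ put
\[
D_{ik}\Theta=\curl(\partial_k^2\Theta\,\ee_i).
\]
To a scale $\ell\le\ell_*$ we attach
\begin{equation}\label{scales}
\e=\ell^\gamma,\quad K=\e^{-\theta},\quad\varrho=\e K^{-2},\quad t_*=\e^2/K,\quad\ell_+=\varrho\ell\ge\ell^{1+2\gamma},\quad\e_+=\ell_+^\gamma .
\end{equation}
Until Section \ref{ss:act}, an object of size $\ell$ is described after rescaling to size one. It then occupies the box
\[
\mathcal B_\ell=\{|x_1|\le\e^{1/3},\ |x_h|\le1,\ 0\le t\le2\e\}.
\]

Let $n$ be a large integer. A function is \emph{negligible} on a subset of $\{t\le2\e\}$ if its spatial derivatives of each order $j\ge0$ are $O(\e^{-C_j}K^{-n})$ there, with exponents $C_j$ independent of $n$. Only finitely many derivatives will be used. Since $K^{-n}=\ell^{n\theta\gamma}$, we can fix $n=n(\theta)$ so that all the negligible quantities that occur are at most $\ell^2$.

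Let $g$ be smooth and non-increasing, with $g=1$ on $(-\infty,1]$ and $g=0$ on $[2,\infty)$. Let $\zeta(x)$ be the product of $g(2|x_1|/\e^{1/3})$ with a fixed cutoff in $x_h$ that equals $1$ for $|x_h|\le\frac9{10}$ and vanishes for $|x_h|\ge1$.

\subsection{Exact shear layers}
Choose $0\ne F_0\in C_c^\infty((0,1))$ and $G_0\in C_c^\infty((2,\infty))$. Let $F(y,\mathsf t)$ and $G(y,\mathsf t)$ be the one-dimensional heat flows of the $n$-th derivatives $F_0^{(n)}$ and $G_0^{(n)}$. Together with their derivatives, they are $O((1+\mathsf t)^{-n/2})$ in $L^1_y\cap L^\infty_y$. We can arrange that
\begin{equation}\label{norm}
\int_0^\infty\|F'''\|_{L^\infty_y}\dd\mathsf t\le\tfrac18,\qquad\int_0^\infty\!\!\int_\R(F'')^2G'''\dd y\dd\mathsf t=4 .
\end{equation}
The first condition is a normalisation of $F_0$. The second integral equals $\int fG_0^{(n+3)}\dd y$, where $f=\int_0^\infty e^{\mathsf t\partial_y^2}[F''(\cdot,\mathsf t)^2]\dd\mathsf t$. The function $f$ is continuous and positive, and it tends to zero at infinity. So it is not a polynomial on $(2,\infty)$, and a suitable $G_0$ exists.

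Fix $\varphi^+\in C_c^\infty(\{|x_h|<\frac14\})$ with integral one, and write $\varphi^+_t=e^{t\Delta_h}\varphi^+$. With $F,G$ evaluated at $(x_1/\e,t/\e^2)$, set
\[
\mm=-\e^{-2}F''',\qquad\chi_0=\e^{-2}G'''\varphi_t^+,\qquad\chi_1=-\tfrac12\e^{-2}F''G''\varphi_t^+ .
\]
Then $\LL\chi_0=0$, $\LL\chi_1=-\mm\chi_0$ and $\chi_1(0)=0$. Let $\chi_2$ solve
\begin{equation}\label{chi2}
(\LL+\mm\partial_2)\chi_2=-\mm\chi_1,\qquad\chi_2(0)=0 .
\end{equation}
Both $\chi_1$ and $\chi_2$ extend smoothly by zero to $t<0$. Since $\mm$ does not depend on $x_h$,
\begin{equation}\label{chi}
\chi:=\chi_0+\partial_2\chi_1+\partial_2^2\chi_2\quad\text{satisfies}\quad\LL\chi+\mm\partial_2\chi=0 .
\end{equation}
Thus $(\curl(\chi\ee_1),\mm\ee_2)$ is an exact solution of \eqref{els}.

\begin{lem}\label{l:layer}
For $0\le t\le2\e$ the following hold.
\begin{itemize}
\item[(a)] $\chi_0,\chi_1,\chi_2$ are negligible where $|x_h|\ge\frac12$ or $|x_1|\ge\frac12\e^{1/3}$.
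\item[(b)] $\mm\chi_0,\chi_1,\chi_2$ are negligible for $t\le t_*$, and $\mm,\chi_0,\chi_1$ are negligible for $t\ge\e/2$.
\item[(c)] $|\nabla_h^j\chi_i|\lesssim_j\e^{-2}$ and $\|\chi_2(t)\|_{L^1}\lesssim\e^{-1}$. For $t\ge\e$ we have $\int\chi_2\dd x=(1+o(1))\e^{-1}$ as $\e\to0$.
\end{itemize}
\end{lem}
\begin{proof}
The claims on $\mm,\chi_0,\chi_1$ follow from Gaussian bounds, from the gap between $\supp F_0$ and $\supp G_0$, and from the decay of $F$ and $G$.

The evolution generated by \eqref{chi2} contracts $L^1$ and $L^\infty$ and commutes with $\nabla_h$. This gives the bounds in (c). Differentiating \eqref{chi2} in $x_1$ and using induction, we get $|\nabla^j\chi_2|\lesssim_j\e^{-2-j}$, and also (b).

The Green function of \eqref{chi2} is the law of a Brownian motion displaced parallel to $\ee_2$. By \eqref{norm} the displacement is at most $\frac18$. Hence $\chi_2=O(\exp(-c\e^{-1/3}))$ where $|x_h|\ge\frac25$ or $|x_1|\ge\frac14\e^{1/3}$. Interpolation with the derivative bounds gives (a). Finally,
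\[
\int\chi_2(t)\dd x=-\frac1{2\e}\int_0^{t/\e^2}\!\!\!\int F'''F''G''=\frac1{4\e}\int_0^{t/\e^2}\!\!\!\int(F'')^2G''',
\]
and \eqref{norm} completes the proof.
\end{proof}

Only $\chi_2$ survives until time $\e$. We define the \emph{output} of the layer by $\vartheta_\ell=-\partial_t[g(t/\e)]\,\zeta\chi_2$. It is supported in $\mathcal B_\ell\cap\{t\ge\e\}$, and by Lemma \ref{l:layer}
\begin{equation}\label{out}
\iint\vartheta_\ell\ge\frac1{2\e},\qquad\|\vartheta_\ell\|_{L^1_{t,x}}\lesssim\frac1\e,\qquad\|D_{12}\vartheta_\ell\|_{L^1_tL^\infty_x}\lesssim\e^{-2}.
\end{equation}

\subsection{Producing a layer from smaller layers}
Let $\Lambda=\{|x_1|\le C_0\e,\ |x_h|\le\frac45\}$. Here $C_0\ge1$ is a constant such that $F_0$, $G_0$ and the potentials of Lemma \ref{l:span} are supported within distance $C_0$ of the origin.

There are twelve \emph{labels} $(\pm,i,k)$ with $i\ne k$. The \emph{sites} with the $j$-th label are the points of $\Lambda\cap K\varrho(\mathbb Z^3+\frac j{12}\ee_1)$. The total number of sites is $O(\e(K\varrho)^{-3})=O(\varrho^{-2}/K)$, so it is at most $\frac14\varrho^{-2}$. Enumerate them as $\bar x_m$, $m=0,1,\dots$, and give them the times
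\begin{equation}\label{times}
\bar t_m=0\quad\text{in Case I},\qquad\bar t_m=4m\varrho^4\le\varrho^2\quad\text{in Case II}.
\end{equation}

Fix a finite set $\mathcal P\subset[0,1]^3$ on which no non-zero polynomial of degree at most $n$ vanishes identically. We choose it so that any two of its points differ by at least $2c>0$ in every coordinate. Let $J=\lceil K^8\rceil$ and $\mathcal P_j=\mathcal P+\frac{cj}J(1,1,1)$ for $0\le j<J$.

At each site we place a \emph{cluster} of \emph{children} $\nu$, one for each $y\in\bigcup_j\mathcal P_j$. A child inherits the label $(\pm,i,k)$ of its site. It carries the map
\[
T_\nu(x,t)=(\bar x_m+\varrho y+\varrho O_\nu x,\ \bar t_m+\varrho^2t),
\]
where $O_\nu$ is the rotation with $O_\nu\ee_1=\ee_i$ and $O_\nu\ee_2=\ee_k$. Its box is $T_\nu\mathcal B_{\ell_+}$ and its output is $\vartheta_\nu=\vartheta_{\ell_+}\circ T_\nu^{-1}$.

A cluster has $O(K^8)\le\varrho^{-8\theta}$ members. Different clusters are at spatial distance at least $K\varrho/20$. Within a cluster the boxes are parallel, and $c/J\gg\e^{1/3}$. Hence \emph{the boxes of the children have pairwise disjoint spatial projections}. They all lie in $\{|x_1|\le2C_0\e,\ |x_h|\le\frac9{10},\ 0\le t\le2\varrho^2\}$.

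We call a pair $V_0$ \emph{admissible} if it is given as
\[
V_0^\pm=\sum_{i\ne k}D_{ik}\Theta^\pm_{ik},\qquad\Theta^\pm_{ik}=\e^{n+1}\partial_1^nH^\pm_{ik},\qquad\supp H^\pm_{ik}\subset\Lambda,\qquad|\nabla^jH^\pm_{ik}|\lesssim_j\e^{-j},
\]
and the sets $\Lambda^\pm=\bigcup_{i,k}\supp H^\pm_{ik}$ are at distance at least $\e$ from each other.

\begin{lem}\label{l:create}
Let $V_0$ be admissible. There are numbers $|c_\nu|\le1$ and a smooth divergence-free pair $V$, supported in $\mathcal B_\ell\cap\{t\le\e\}$, with the following properties. Put $f^\pm=\sum c_\nu D_{ik}\vartheta_\nu$, summed over the children of sign $\pm$.
\begin{itemize}
\item[(a)] $\LL V-f$ is the curl of a negligible field supported in $\mathcal B_\ell$, and $|V|\lesssim\e^{-11/2}$.
\item[(b)] $V-e^{t\Delta}V_0$ is negligible for $t\ge t_*$, and $Q(V)$ is negligible for $t\le t_*$.
\item[(c)] On the box of a child of sign $\pm$ at the site $\bar x_m$, the field $V^\mp$ is negligible. So is $V^\pm$ for $t\le\bar t_m+\varrho^2\e_+$.
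\end{itemize}
The field $V^\pm$ and the coefficients of sign $\pm$ depend linearly on the $H^\pm_{ik}$.
\end{lem}
\begin{proof}
Fix a label and write $\Theta=\Theta^\pm_{ik}$. For a polynomial $\mathsf p_0$ of degree at most $n$, let $\mathsf p(\cdot,t)=e^{-t\Delta}\mathsf p_0$. For each site and each $j$, we choose the coefficients of the children indexed by $\mathcal P_j$ so that
\begin{equation}\label{mom}
\sum_\nu c_\nu\iint\mathsf p\,\vartheta_\nu=J^{-1}(K\varrho)^3\Theta(\bar x_m)\,\mathsf p_0(\bar x_m)\qquad\text{for all }\mathsf p_0 .
\end{equation}

To see that this is possible, pass to the variables $((x-\bar x_m)/\varrho,t/\varrho^2)$. After normalisation, the $\vartheta_\nu$ are the translates by $y\in\mathcal P_j$ of one function $\tilde\vartheta$ of integral one. By \eqref{out}, $\tilde\vartheta$ has bounded support and bounded $L^1$ norm. Define $\mathcal A\mathsf p_0(y)=\iint\mathsf p(x+y,t)\tilde\vartheta(x,t)$. Then $\mathcal A$ is the identity plus a bounded operator that lowers the degree, so it has a bounded inverse. By the choice of $\mathcal P$, there are weights $w_y=O(1)$ with $\mathsf p_0(0)=\sum_{y\in\mathcal P_j}w_y\,\mathcal A\mathsf p_0(y)$ for all $\mathsf p_0$. So \eqref{mom} holds with
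\[
c_\nu=\frac{w_y(K\varrho)^3\Theta(\bar x_m)}{J\iint\vartheta_\nu},\qquad|c_\nu|\lesssim\frac{K^3\varrho^3\e}{K^8\varrho^5\e^{-1}}=K^{-1}.
\]

Let $A$ solve $\LL A=\sum c_\nu\vartheta_\nu$, summed over the children with this label, with $A=0$ for $t\le0$. We claim that $A-e^{t\Delta}\Theta$ is negligible for $t_*\le t\le2t_*$.

Regard the heat kernel, or one of its derivatives, as a function of the source point. Its parabolic Taylor polynomial of degree $n$ at $(\bar x_m,0)$ solves the backward heat equation, so it has the form $\mathsf p$. On the cluster the remainder is $O(\e^{-C}(\varrho/\sqrt{t_*})^{n+1})$, and $\varrho/\sqrt{t_*}=K^{-3/2}$. By \eqref{mom}, $A$ is therefore negligibly close to $\sum_m(K\varrho)^3\Theta(\bar x_m)e^{t\Delta}\delta_{\bar x_m}$. This is a Riemann sum for $e^{t\Delta}\Theta$. Its mesh is $K^{-1/2}\sqrt{t_*}$, and each derivative of the integrand costs $O(t_*^{-1/2})$. Poisson summation proves the claim.

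Now set
\[
V^\pm=\sum_{i\ne k}D_{ik}\Big[\zeta\,g(2t/\e)\Big(g(t/t_*)A^\pm_{ik}+(1-g(t/t_*))e^{t\Delta}\Theta^\pm_{ik}\Big)\Big].
\]
All three cutoffs equal $1$ on the boxes of the children. The terms containing a derivative of $g(t/t_*)$ are negligible by the claim. The errors caused by $\zeta$ are negligible by Gaussian decay. Those caused by $g(2t/\e)$ are negligible because $|\nabla^je^{t\Delta}\Theta|\lesssim\e^{1-j}(\e^2/t)^{n/2}$. This proves the first assertions of (a) and (b). By \eqref{out},
\[
|D_{ik}A|\lesssim\varrho^{-2-8\theta}\cdot\varrho^{-1}\e_+^{-2}\le\e^{-11/2},
\]
which gives the bound on $V$.

For $t\le t_*$, the field $V^\pm$ and its derivatives are $O(e^{-cK})$ at distance at least $\e/4$ from $\Lambda^\pm$. So $Q(V)$ is negligible there. On the box of a child we have $t\le2\varrho^2$, so the other clusters contribute $O(e^{-cK^2})$. The child's own cluster contributes only to $V^\pm$, and only after the time $\bar t_m+\varrho^2\e_+$. This proves (c).
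\end{proof}

\begin{lem}\label{l:block}
There is a smooth divergence-free pair $Z$, supported in $\mathcal B_\ell$, with $|Z|\le\e^{-6}$ and with $Z^-=0$ for $t\ge\e$. It has property (c) of Lemma \ref{l:create}. For $|a|\le1$, the pair $Z_a=(aZ^+,Z^-)$ satisfies
\begin{equation}\label{block}
\LL Z_a+\DD Q(Z_a)=(af^+,f^-)-(aD_{12}\vartheta_\ell,0)+\div E_a .
\end{equation}
Here $f$ is as in Lemma \ref{l:create}, and $E_a$ is a negligible pair of matrix fields, affine in $a$ and supported in $\mathcal B_\ell$.
\end{lem}
\begin{proof}
Let $\varphi^-\in C_c^\infty(\{|x_h|<\frac45\})$ equal $1$ for $|x_h|\le\frac34$. Apply Lemma \ref{l:create} with
\[
H^-_{31}=F_0(x_1/\e)\varphi^-,\qquad H^+_{i1}=-G_0(x_1/\e)\partial_i\varphi^+\quad(i=2,3),
\]
and with the other potentials equal to zero. The identity $\curl\nabla\partial_1^2\Theta=0$ reads
\[
\curl(\partial_1^3\Theta\,\ee_1)=-D_{21}\partial_2\Theta-D_{31}\partial_3\Theta .
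\]
It shows that $e^{t\Delta}V_0^+=\curl(\chi_0\ee_1)$. Also, $e^{t\Delta}V_0^--\mm\ee_2$ is negligible for $|x_h|\le\frac23$. With $\hat\zeta=g(t/\e)\zeta$, define
\[
Z^-=V^-,\qquad Z^+=V^++\curl(\tilde\chi\ee_1),\qquad\tilde\chi=\partial_2(\hat\zeta\chi_1)+\partial_2^2(\hat\zeta\chi_2).
\]
The bound on $Z$ and property (c) follow from Lemma \ref{l:layer}(b),(c).

Let $Q_0=\mm\ee_2\otimes\curl(\hat\zeta\chi\ee_1)$. We claim that $Q(Z)-Q_0$ is negligible. For $t\le t_*$, both terms are negligible. For $t\ge t_*$, the field $Z^+$ is negligibly close to $\curl(\hat\zeta\chi\ee_1)$. The latter is negligible for $|x_h|\ge\frac12$, and elsewhere $Z^--\mm\ee_2$ is negligible. This proves the claim.

Since $\mm$ depends only on $(x_1,t)$, we have the exact identity
\[
\DD Q_0=\big(\curl(\mm\,\partial_2(\hat\zeta\chi)\,\ee_1),\,0\big).
\]
By \eqref{chi} and Lemma \ref{l:layer}(a),(b), the function $\LL\tilde\chi+\mm\partial_2(\hat\zeta\chi)+\partial_2^2\vartheta_\ell$ is negligible. Finally $Q(Z_a)=aQ(Z)$, and a curl is the divergence of an antisymmetric matrix. This gives \eqref{block}.
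\end{proof}

\subsection{Actuators}\label{ss:act}
We now iterate the construction of children, in physical variables. Start with $\mathcal B_\ell$, scaled parabolically to size $\ell$. This is the only \emph{node} of level $0$. The nodes of level $j+1$ are the children of the nodes of level $j$. A node of level $j$ has size $L_j$, where $L_0=\ell$ and $L_{j+1}=(L_j)_+$. There are at most $(\ell/L_j)^{2+8\theta}$ such nodes, and their boxes have disjoint spatial projections.

Let $\Sigma$ be the set of points that lie in a box of every level, and let $\rho=d(\cdot,\Sigma)$. The set $\Sigma$ is compact, has measure zero, and meets every box.

\begin{prop}\label{p:act}
Let $\ell\le\ell_*$ and $0<\kappa\le\e^{14}$. For each $a\in\R^{3\times3}$ with $|a|\le1$ there are a divergence-free pair $Y=Y^{(p)}+Y^{(c)}\in L^2_{t,x}$, a matrix field $S$, and a pair of matrix fields $E\in L^1_{t,x}$, all supported in $B(0,\ell)$, such that
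\begin{equation}\label{acteq}
\LL Y+\DD Q(Y)=\DD S+\div E,\qquad\iint S=\kappa\ell^3a .
\end{equation}
At each point outside $\Sigma$ they are continuous in $a$, and
\begin{gather}
|S|\lesssim\kappa\e^{-5}\ell^{-2}\mathbf 1_{\{t\ge t_*\ell^2\}},\qquad|Y^{(p)}|\le\kappa^{1/2}\e^{-7}\ell^{-1},\label{act1}\\
|Y^{(p)}|+|Y^{(c)}|+|E|\lesssim\rho^{-1-6\gamma},\qquad Y^{(c)}=0\ \text{ where }\rho>2\ell_+.\label{act2}
\end{gather}
\end{prop}
\begin{proof}
\emph{Level $0$.} In rescaled variables, apply Lemma \ref{l:create} to the admissible pair $V_0=\e^{-2}(u^+[a],u^-)(x/\e)$ given by Lemma \ref{l:span}. Put
\[
Y^{(p)}=(\kappa/\e)^{1/2}V,\qquad S=Q(Y^{(p)})\mathbf 1_{\{t\ge t_*\}} .
\]
The rest of $Q(Y^{(p)})$ is negligible. We have $\int_0^\infty\!\int Q(e^{t\Delta}V_0)=\e a$, and the part of this integral outside $\mathcal B_\ell\cap\{t\ge t_*\}$ is $o(\e)$. By Lemma \ref{l:create}(b), the linear map $a\mapsto\kappa^{-1}\iint S$ is thus $\mathrm{Id}+o(1)$. Composing with its inverse, we may assume that it is the identity. Scaling to size $\ell$ gives \eqref{act1} and the integral in \eqref{acteq}.

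\emph{Higher levels.} To each node $\nu$ of level $j\ge1$ we attach a copy $Z_\nu$ of the pair $Z_{a_\nu}$ from Lemma \ref{l:block}, taken at the scale $L_j$. It is moved to the box of $\nu$ by the symmetries of \eqref{els}: translation, rotation, parabolic scaling and, for a child of sign $-$, exchange of the two components relative to its parent. In the variables of the parent, $D_{12}\vartheta_{L_j}$ becomes $D_{ik}\vartheta_\nu$.

We let $a_\nu\in[-1,1]$ be the coefficient of $D_{ik}\vartheta_\nu$ in the equation of the parent. By \eqref{block}, the outputs of the children then cancel the force in that equation. Let $Y^{(c)}=\sum_\nu Z_\nu$.

The fields of level $j$ have disjoint supports, on which $\rho\le2L_j$, and they are bounded by $L_j^{-1-6\gamma}$. This gives the assertions on $Y$ in \eqref{act2}. Their sum has squared $L^2_{t,x}$ norm $O(L_j^{1-8\theta-12\gamma})$, so the series converges in $L^2_{t,x}$. If the series is stopped before level $j$, the uncancelled force consists of third derivatives of functions of total $L^1$ norm $O(L_j^{3-8\theta-\gamma})$. So this force tends to zero in distributions.

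\emph{Errors.} It follows that \eqref{acteq} holds, where $E$ collects the negligible errors of the nodes and the cross terms between different nodes. The error of each node is $O(1)$ in physical variables. A cross term $Q(Z_\nu,Z_{\nu''})$ occurs only if one node, say $\nu''$, descends from the other. Here $Z_\nu$ means $Y^{(p)}$ at level $0$.

Let $\nu$ have level $j$, and let $\nu'$ be its child whose box contains that of $\nu''$. Say that $\nu'$ has sign $+$. We use property (c) of Lemma \ref{l:create}. Until the output of $\nu'$ begins, both components of $Z_\nu$ are negligible on the box of $\nu'$. After that time, the only non-zero field of $\nu'$ and its descendants is $Z^+_{\nu'}$. It is multiplied only by $Z^-_\nu$, which is still negligible. Hence $|Q(Z_\nu,Z_{\nu''})|\lesssim L_j|Z_{\nu''}|$. Summing over $j$ and $\nu''$ gives the bound on $E$.
\end{proof}

A \emph{dyadic cube} of side $s$ is the product of a spatial dyadic cube of side $s$ and a $4$-adic time interval of length $s^2$. Consider the maximal dyadic cubes $W$ with $d(W,\Sigma)\ge10s$. They partition the complement of $\Sigma$, and $10s\le\rho\le23s$ on each of them. Those with $s\le\ell_+$ are called the \emph{cubes of the actuator}. They cover $\{0<\rho\le10\ell_+\}$, and one of them has side at least $\ell_+/3$.

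We have $\Sigma\subset\{|x|\le\frac9{10}\ell,\ 0\le t\le2\ell_+^2\}$ and $\ell_+^2=K^{-3}t_*\ell^2$. Hence every cube $W$ of the actuator satisfies
\begin{equation}\label{early}
\{d(\cdot,W)\le s\}\subset B(0,\ell)\cap\{t<t_*\ell^2\}.
\end{equation}
In particular, the cascade is over before the stress $S$ is switched on.

\begin{lem}\label{l:whit}
The cubes of side $s$ of an actuator of size $\ell$ have the following properties.
\begin{itemize}
\item[(a)] At most $Cs^{-10\gamma}$ of them have the same spatial projection.
\item[(b)] Their number is at most $Cs^{-10\gamma}(\ell/s)^{2+8\theta}$.
\item[(c)] In Case I they lie in $\{|t|\le Cs^2\}$. In Case II, at most $Cs^{-10\gamma}(\ell/s)^{8\theta}$ of them have the same time interval.
\end{itemize}
\end{lem}
\begin{proof}
Choose $j\ge1$ with $L_j\le s<L_{j-1}$, so that $L_j\ge s^{1+2\gamma}$. Each cube is within distance $Cs$ of a node of level $j$, and each node accounts for $O(1)$ cubes. This gives (b). It also gives (a), because the projections of these nodes are disjoint and have volume at least $L_j^{3+\gamma}$. In Case I we have $\Sigma\subset\{t=0\}$, which gives (c).

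In Case II, consider a node of level $i<j$ in its own variables. By \eqref{times}, the members of its $m$-th cluster and all their descendants start at times in $[\bar t_m,\bar t_m+2\varrho^4]$. A time interval of physical length $L_{j+1}^2$ has length at most $\varrho^4$ in these variables, so it meets at most one of these intervals. Hence at most $(\ell/L_j)^{8\theta}$ nodes of level $j$ start in it. An interval of length $Cs^2$ is covered by $O(s^{-9\gamma})$ such intervals, and (c) follows.
\end{proof}

\section{Correction step: construction and estimates for the perturbation}\label{s:pert}
We return to $\Omega$ and to the setting of Proposition \ref{p:main}. In this section we fix the positions of infinitely many actuators. Their amplitudes $a$ are chosen in Section \ref{s:stress}.

\subsection{Placing the actuators}
We call $W_0=\T^3\times[0,\tau)$ the \emph{root}. We place actuators in $W_0$, then in each cube of each of these actuators, and so on. This produces successive generations of cubes. The parameters of the root, and of a cube $W\ne W_0$ of side $s$, are
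\[
\begin{array}{lllll}
W_0:&s=1,&\ell=\ell_0,&\mu=\mu_0:=\ell_0^\gamma,&\delta=\delta_0:=\sigma_0\mu_0^3,\\[2pt]
W\ne W_0:&&\ell=s^\beta,&\mu=s^{\theta^3},&\delta=s^\theta .
\end{array}
\]
In both cases put $r=\ell/s$ and $\sigma=\delta\mu^{-3}$, and let $h\in(\frac12\mu^{40},\mu^{40}]$ be a power of $2$. We add a subscript $W$ when needed, and we mark the parameters of a second cube $\tilde W$ with tildes. By \eqref{par},
\begin{equation}\label{rel}
r^{\theta^2}\le\mu\le\ell^\gamma\le\mu_0,\qquad r\le\sigma\le\mu^{-1},\qquad r\le\ell^{\theta/2},\qquad\log(1/\ell)\le\mu^{-1}.
\end{equation}
The root is called \emph{large} if $\sigma_0=\ell_0^{-\gamma}$. In every other case $W$ is called \emph{ordinary}, and then $\delta\le r^{1-3\theta}$.

Divide $W$ into dyadic \emph{cells} $\cc$ of side $hs$. In each cell we place $N=k^3$ actuators of size $\ell$ with $\kappa=h$, where $k=\lceil(\sigma h^4r^{-3})^{1/3}\rceil$. If $\#_W$ is the number of actuators of $W$, then
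\begin{equation}\label{cap}
\sigma s^{-2}|\cc|\le Nh\ell^3\le8\sigma s^{-2}|\cc|,\qquad\#_W\le Nh^{-5}\le8\sigma h^{-1}r^{-3}.
\end{equation}
For ordinary $W$, the last quantity is at most $r^{-2-4\theta}$.

We now specify the centres $P_\alpha=(x_\alpha,t_\alpha)$ of these actuators. Split the spatial projection of a cell into $k^3$ equal cubes and start from their midpoints.
\begin{itemize}
\item For a large root, the $x_\alpha$ are these midpoints and $t_\alpha$ is the middle time of the cell. The spacing is $h/k\ge\frac12(\sigma h)^{-1/3}\ell\ge10\ell$.
\item For ordinary $W$, the spacing is $hs/k\ge r^{0.7}s$. In the $j$-th time layer of cells, $0\le j<h^{-2}$, we shift the midpoints by $jr^{3/4}s\,\ee_1$. The shifts are at most $r^{0.74}s$. So all the points $x_\alpha$ of $W$ are at distance at least $r^{3/4}s$ from each other and from the spatial boundaries of the cells. In Case I, $t_\alpha$ is the middle time of the cell. In Case II, the $N$ times are equally spaced over the middle third of the cell's time interval.
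\end{itemize}

We write $Y_\alpha,S_\alpha,E_\alpha,\rho_\alpha$ for the objects of Proposition \ref{p:act} translated to $P_\alpha$. The cubes of $\alpha$ are taken from one fixed dyadic grid, which does not affect Section \ref{ss:act}. Let $B_\alpha=B(P_\alpha,\ell)$ and $t^*_\alpha=t_\alpha+t_*\ell^2$. Each $B_\alpha$ lies in its cell. Two balls $B_\alpha$ are disjoint unless one of the actuators descends from the other. In particular, cubes of equal side are disjoint.

Below, $\Gamma=1$ if the root is ordinary. If the root is large, $\Gamma\ge1$ is a finite number depending on $\ell_0$.

\begin{lem}\label{l:count}
The cubes $W\ne W_0$ of all generations have the following properties.
\begin{itemize}
\item[(a)] At most $Cs^{-\theta^3}(D/s)^3$ cubes of side $s$ meet a given ball of radius $D\ge s$. Consequently
\begin{equation}\label{shell}
\sum_{W\text{ of side }s}s^3(D+d(P,W))^{-4}\lesssim s^{-\theta^3}D^{-1}\qquad(D\ge s).
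\end{equation}
\item[(b)] $\sum_Ws_W^{2+9\theta}\le\Gamma$ and $\sum_Ws_W^{3+\theta}\le\delta_0$.
\item[(c)] In Case I, the cubes of side $s$ have at most $s^{-\theta}$ different time intervals. In Case II, at most $\Gamma s^{-9\theta}$ of them have the same time interval.
\end{itemize}
\end{lem}
\begin{proof}
In each part we show that a weighted count is at least halved from one generation to the next. We use Lemma \ref{l:whit} and \eqref{rel} throughout.

(a) Give weight $s^{\theta^3}$ to each cube whose projection contains a given point $x$. The cubes of one actuator weigh $O(\ell^{\theta^3-10\gamma})$. If the actuator is placed in a cube $W\ne W_0$, this is at most $\frac12s_W^{\theta^3}$, and at most one actuator of $W$ lies over $x$. At most $h^{-2}$ actuators of the root lie over $x$, so the first generation weighs $O(\ell_0^{\theta^3-90\gamma})\le\frac12$. The total weight is therefore at most $1$. This proves the count, and \eqref{shell} follows by summing over dyadic shells.

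(b) Use the weight $s^{2+9\theta}$. The cubes of one actuator weigh $O(\ell^{2+9\theta-10\gamma})$. For ordinary $W$ we have $\#_W\ell^{2+9\theta-10\gamma}\le r^{5\theta}\ell^{-10\gamma}s^{2+9\theta}\ll s^{2+9\theta}$. Hence
\[
\sum_Ws_W^{2+9\theta}\lesssim\#_{W_0}\ell_0^{2+9\theta-10\gamma},
\]
which gives the first bound. Since $s_W\le\ell_0$, it also gives $\sum s_W^{3+\theta}\lesssim\sigma_0\ell_0^{\theta-50\gamma}\ll\delta_0$ by \eqref{cap}.

(c) In Case I, give weight $s^\theta$ to each time interval that occurs in a generation, without multiplicity. All cubes with a given interval place their actuators at the same $h^{-2}$ times. The intervals that they produce weigh $O(h^{-2}\ell^\theta)\ll s^\theta$. This also holds for the root.

In Case II, give weight $s^{9\theta}$ to each cube whose time interval contains a given $t$. An ordinary $W$ has $O(h^{-3}(1+Nr^2h^{-2}))=O(r^{-4\theta})$ actuators with $|t-t_\alpha|\le\ell^2$. Their cubes weigh $O(r^{-4\theta}\ell^{9\theta-10\gamma})\ll s^{9\theta}$. A large root has finitely many actuators, which accounts for $\Gamma$.
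\end{proof}

\subsection{A majorant for the corrector}
For $W$ a cube or the root, and for an actuator $\alpha$ placed in $W$, define
\begin{gather*}
\phi_W=\frac{s^3}{(s+d(\cdot,W))^4},\qquad\phi_\alpha=\frac{\ell^3}{(\ell+d(\cdot,P_\alpha))^4},\qquad\psi_\alpha=h\mu^{-6}\phi_\alpha\mathbf 1_{\{t\ge t^*_\alpha\}},\\
\omega_W=\sum_\alpha\psi_\alpha\mathbf 1_{B(P_\alpha,hs/2)},\qquad\upsilon_W=\mu^{13}\ell^{-1}\sum_\alpha\mathbf 1_{B_\alpha}.
\end{gather*}
Here and in Lemma \ref{l:one}, the sums run over the actuators placed in $W$. By \eqref{act1}, $\sum_\alpha|Y_\alpha^{(p)}|\le\upsilon_W$. The corrector will be bounded by
\[
\Phi=\sum_W(\delta_W\phi_W+\omega_W),
\]
where the sum includes the root. We also use the Kato norm
\[
\kk(f)=\sup_P\int_\Omega d(P,P')^{-4}|f(P')|\dd P' .
\]

\begin{lem}\label{l:one}
For every $W$, including the root,
\begin{gather}
\sum_\alpha\psi_\alpha\le\omega_W+C\mu^{-9}\delta\phi_W,\label{tail}\\
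\omega_W+\upsilon_W\lesssim\ell^{-1},\qquad\int(\omega_W+\upsilon_W)\le\delta s^4,\qquad\kk(\omega_W+\upsilon_W)\lesssim\mu^{13}.\label{sing}
\end{gather}
The actuators of a single cell $\cc$ contribute $O(\mu^{31}\delta s^{-1}|\cc|)$ to the integral.
\end{lem}
\begin{proof}
By \eqref{cap}, the numbers $h\mu^{-6}\ell^3$ add up to at most $8\mu^{-9}\delta s^{-2}|\cc|$ in each cell. So the part of $\sum\psi_\alpha$ omitted from $\omega_W$ is at most $C\mu^{-9}\delta s^{-2}\int_Wd(\cdot,P')^{-4}\dd P'$. With \eqref{conv}, this gives \eqref{tail}.

We have $\int_{B(P_\alpha,hs)}\phi_\alpha\lesssim\ell^3hs$ and $N\ell^4\lesssim rh^{-1}\sigma s^{-1}|\cc|$. These give the bound for one cell, and hence the bound for the integral.

Fix a point $P$. Only $O(1)$ cells lie within distance $2hs$ of $P$. In each of them the points $x_\alpha$ are $\ell$-separated, so
\[
\sum_\alpha\frac{\ell^4}{(\ell+d(P,P_\alpha))^4}\lesssim1,\qquad\sum_\alpha\frac{\ell^3}{(\ell+d(P,P_\alpha))^3}\lesssim\log\frac1\ell .
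\]
The first sum gives the pointwise bound in \eqref{sing}. By \eqref{conv}, these cells contribute $O(\mu^{13}+h\mu^{-6}\log\frac1\ell)$ to the Kato integral at $P$. The other cells contribute $O(\mu^{31}\delta)$.
\end{proof}

The next estimate ensures that the actuators of a cube are strong enough for their task.

\begin{lem}\label{l:avg}
For every cell $\cc$ of a cube $W\ne W_0$ we have $|\cc|^{-1}\int_\cc\Phi\lesssim\mu^{-1}\delta s^{-1}$.
\end{lem}
\begin{proof}
Call a cube $\tilde W\ne W_0$ \emph{close} to $W$ if $d(W,\tilde W)\le\max(s,\tilde s)$. If $\tilde W$ is not close, then $\omega_{\tilde W}=0$ on $W$.

Let $W$ and $\tilde W$ be close, and let them be cubes of the actuators $\alpha$ and $\tilde\alpha$. By \eqref{early}, $B_\alpha$ meets $B_{\tilde\alpha}$. So one of the following holds:
\begin{itemize}
\item[(i)] $\tilde\alpha=\alpha$, and $s/4\le\tilde s\le4s$;
\item[(ii)] $\tilde\alpha$ descends from $\alpha$, and $\tilde s\le(4s)^\beta\le hs$;
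\item[(iii)] $\alpha$ descends from $\tilde\alpha$, and $s\le(4\tilde s)^\beta$.
\end{itemize}
The bound in (i) holds because $10s\le\rho_\alpha\le23s$ on $W$, and likewise on $\tilde W$. The bound in (ii) follows by applying (i) to the cube of $\alpha$ that contains $\tilde W$. Case (iii) is symmetric.

Consider first the terms $\tilde\delta\phi_{\tilde W}$ for which $\tilde s\ge s/4$ or $\tilde W$ is not close. By \eqref{shell}, their sum on $W$ is at most
\[
C\sum_{\tilde s}\frac{\tilde s^{\,\theta-\theta^3}}{\max(s,\tilde s)}\lesssim\mu^{-1}\delta s^{-1}.
\]

For a cube of type (ii), \eqref{sing} shows that the average of $\tilde\delta\phi_{\tilde W}+\omega_{\tilde W}$ over $\cc$ is $O(\tilde\delta\tilde s^3(hs+d(\cc,\tilde W))^{-4})$. By \eqref{shell}, these averages add up to $O((hs)^{-1}s^{\beta(\theta-\theta^3)})$. This is $O(\delta/s)$, because $\beta(\theta-\theta^3)-40\theta^3>\theta$.

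For the cubes of type (i), only $O(1)$ cells contribute to $\omega_{\tilde W}$ on $\cc$, and they are comparable in size to $\cc$. By Lemma \ref{l:one} the average is $O(\delta/s)$.

For type (iii), $W$ lies in the ball of an actuator $\alpha'$ that is placed in some cube of $\tilde\alpha$. By \eqref{early}, $\psi_{\alpha'}=0$ on $W$. All actuators of $\tilde W$ other than $\alpha'$ have centres at distance at least $\frac12\tilde r^{3/4}\tilde s$ from $W$, and these centres are $\tilde r^{3/4}\tilde s$-separated in space. So on $W$
\[
\omega_{\tilde W}\lesssim\tilde\ell^{\,3}(\tilde r^{3/4}\tilde s)^{-4}=1/\tilde s .
\]
There are $O(1)$ such cubes of each side, so their total is $O(s^{-1/\beta})=O(\delta/s)$.

It remains to treat the root. We have $\delta_0\phi_{W_0}\le1$. For an ordinary root, the last argument gives $\omega_{W_0}\lesssim1$ on $W$. For a large root, $\omega_{W_0}=0$ on $W$. Indeed, the actuators in the time layer of $W$ share one time $t^*_\alpha$, which comes after $W$, and the other actuators are farther away than $h_{W_0}/2$.
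\end{proof}

\subsection{Estimates for the perturbation}
If $W$ is a largest cube of an actuator $\alpha$ of size $\ell$, then $s_W\ge\frac13\ell^{1+2\gamma}$, and so
\begin{equation}\label{top}
\phi_\alpha\lesssim\ell^{-6\gamma}\phi_W .
\end{equation}

\begin{prop}\label{p:X}
Let $\Psi=\sum_{W\ne W_0}s_W^{-\theta}\phi_W$. For every choice of amplitudes,
\[
\Phi+\sum_\alpha\big(|Y^{(p)}_\alpha|+|Y^{(c)}_\alpha|\big)\lesssim\delta_0+\Psi\quad\text{a.e.},\qquad\|\Psi\|_X\lesssim\Gamma\ell_0^\theta .
\]
\end{prop}
\begin{proof}
The first bound follows from \eqref{act2} and \eqref{top}, since $\psi_\alpha+|Y^{(p)}_\alpha|\lesssim\phi_\alpha$.

For the second, consider the cubes of side $s$ with a given time interval $I$. Let $A\subset\T^3$ be the union of their projections, let $f_I$ be the sum of their functions $\phi_W$, and put $\varpi=s+\dist(t,I)^{1/2}$. Then
\[
f_I(x,t)\lesssim\int_A(\varpi+|x-y|)^{-4}\dd y .
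\]
We use Lemma \ref{l:count}(b),(c).

In Case I we have $|A|\le\Gamma s^{1-9\theta}$, and Young's inequality gives $\|f_I(t)\|_{L^q}\lesssim\varpi^{-1}|A|^{1/q}$. Since $p>2$, $\|\varpi^{-1}\|_{L^p_t}\lesssim s^{2/p-1}$. There are at most $s^{-\theta}$ intervals. So the cubes of side $s$ contribute $O(\Gamma s^{2/p+1/q-1-11\theta})$ to $\|\Psi\|_{L^p_tL^q_x}$.

In Case II we have $|A|\le\Gamma s^{3-9\theta}$ and $\|f_I(t)\|_{L^q}\lesssim|A|\varpi^{3/q-4}$. Since $q\ge2$, the sum of $\varpi^{3/q-4}$ over all $I$ is $O(s^{3/q-4})$. So the contribution is $O(\Gamma s^{3/q-1-10\theta})$.

In both cases this is $O(\Gamma s^\theta)$, and we sum over dyadic $s\le\ell_0$.
\end{proof}

\section{Correction step: estimates for the stresses}\label{s:stress}
Let $w$ be a pair of vector fields with $|w|\le\Phi$. We choose the amplitudes one generation at a time. Put $M_{W_0}=M_0$. For a cube $W$ of an actuator $\alpha$ whose amplitude is already known, put $M_W=Q(w,Y^{(c)}_\alpha)\mathbf 1_W$. All the actuators in a cell $\cc$ of $W$ receive the amplitude
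\begin{equation}\label{amp}
a=-(Nh\ell^3)^{-1}\int_\cc M_W .
\end{equation}
For $W\ne W_0$, \eqref{act2} gives
\begin{equation}\label{MW}
|M_W|\lesssim\mu^{-1}s^{-1}\Phi\,\mathbf 1_W .
\end{equation}
By Lemma \ref{l:avg}, $\int_\cc|M_W|\le C\mu^{-2}\delta s^{-2}|\cc|\le\sigma s^{-2}|\cc|$. For the root, the bound $\sigma s^{-2}|\cc|$ holds by hypothesis. So $|a|\le1$ by \eqref{cap}, and the definition is consistent.

Let $Y=\sum_\alpha Y_\alpha$ and $Y^{(p)}=\sum_\alpha Y^{(p)}_\alpha$. Let $U_\alpha$ be the sum of $U$ and the fields of the actuators from which $\alpha$ descends. From now on we identify a single matrix $M$ with the pair $(M,M^{\mathsf T})$. By \eqref{acteq}, $z=U+Y+w$ satisfies
\begin{equation}\label{total}
\LL z+\PP\DD Q(z)=\LL w+\PP\div(M^{\rm lin}+M^{\rm osc}+M^{\rm err}),
\end{equation}
where
\begin{align*}
M^{\rm lin}&=Q(w,U+Y^{(p)})+Q(w),\\
M^{\rm osc}&=\sum_WM_W+\sum_\alpha S_\alpha,\\
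M^{\rm err}&=\sum_\alpha\big(E_\alpha+Q(Y_\alpha,U_\alpha)\big).
\end{align*}
By \eqref{act1}, \eqref{act2}, \eqref{top} and Proposition \ref{p:X}, these series are dominated by an integrable function that does not depend on $w$.

Define
\[
\KK M(t)=\int_0^te^{(t-t')\Delta}\PP\div M(t')\dd t',\qquad\II f(P)=\int_{\Omega\cap\{t'<t\}}d(P,P')^{-4}f(P')\dd P',
\]
where $P=(x,t)$ and $P'=(x',t')$. By \eqref{oseen}, $|\KK M|\lesssim\II|M|$.

\subsection{Estimates for the linear and quadratic terms}
Set
\[
\|f\|_*=\kk(f)+\sup_W\sup_B\mu_W^{-9}\,\kk(f\mathbf 1_B),
\]
where $W$ runs over the cubes and the root, and $B$ runs over all balls of radius $h_Ws_W$.

\begin{lem}\label{l:3G}
For $f\ge0$ we have $\II(f\Phi)\lesssim\|f\|_*\Phi$ at every point.
\end{lem}
\begin{proof}
By \eqref{3G}, $\II(f\phi_W)\lesssim\kk(f)\phi_W$. The operator $\II$ preserves support in $\{t\ge t^*_\alpha\}$. Hence \eqref{3G} also gives $\II(f\omega_W)\lesssim\mu^9\|f\|_*\sum_\alpha\psi_\alpha$. Now apply \eqref{tail} and sum over $W$.
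\end{proof}

For $P\in\Omega$ let $f_P=\sum_{W\ne W_0}\mu_W^{-1}s_W^{-1}\mathbf 1_{W\cap B(P,3h_Ws_W)}$.

\begin{lem}\label{l:small}
We have $\|\Phi\|_*+\|\sum_W\upsilon_W\|_*+\sup_P\|f_P\|_*\lesssim\mu_0^2$ and $\|U\|_*\lesssim c_0+\mu_0^2$.
\end{lem}
\begin{proof}
A bounded function satisfies $\|f\|_*\lesssim(\sqrt\tau+\mu_0^{31})\|f\|_{L^\infty}$. This handles $\delta_0\phi_{W_0}\le\mu_0^2$. It also handles $U$, since $\|U\|_{L^\infty}\le c_0\tau^{-1/2}\le\mu_0^{-1}$.

Group the remaining terms of each function by the side $\tilde s$ of their cube, with $\tilde s=1$ for the root. Each group $f_{\tilde s}$ satisfies
\begin{equation}\label{level}
f_{\tilde s}\lesssim1/\tilde\ell,\qquad\kk(f_{\tilde s})\lesssim\tilde\mu^{12}.
\end{equation}
We check this for the three kinds of terms.
\begin{itemize}
\item For $\sum\tilde\delta\phi_{\tilde W}$, Lemma \ref{l:count}(a) and \eqref{conv} give the bounds $\tilde\delta\tilde\mu^{-1}/\tilde s$ and $\tilde\delta\tilde\mu^{-1}\log(1/\tilde s)$.
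\item For $\sum(\omega_{\tilde W}+\upsilon_{\tilde W})$, apply \eqref{sing} to the $O(1)$ cubes within distance $2\tilde s$ of a given point. By \eqref{sing} and \eqref{shell}, the other cubes add $O(\tilde\delta\tilde\mu^{-1})$ to the Kato integral.
\item For $f_P$, the bounds are $\tilde\mu^{-1}/\tilde s$ and $\tilde h\tilde\mu^{-1}$.
\end{itemize}

Summing \eqref{level} gives $\kk(\sum f_{\tilde s})\lesssim\mu_0^{12}$. This also controls the part of $\|\cdot\|_*$ that comes from the root. Now let $W\ne W_0$ and let $B$ have radius $hs$. The groups with $\tilde\ell\ge s$, which include the root, contribute at most $C\sum hs/\tilde\ell\lesssim h$ to $\kk(\mathbf 1_B\sum f_{\tilde s})$. The other groups have $\tilde s<s^{1/\beta}$ and contribute $O(\mu^{12/\beta})$. Both amounts are $O(\mu^9\mu_0^2)$.
\end{proof}

Since $|M^{\rm lin}|\lesssim(|U|+\sum_W\upsilon_W+\Phi)\Phi$, the two lemmas give the following.

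\begin{prop}\label{p:lin}
$|\KK M^{\rm lin}|\lesssim(c_0+\mu_0)\Phi$.
\end{prop}

\subsection{Estimates for the oscillation stress}
\begin{prop}\label{p:osc}
$|\KK M^{\rm osc}|\lesssim\mu_0\Phi$.
\end{prop}
\begin{proof}
For a cell $\cc$ of $W$, let $M_\cc$ be the sum of $M_W\mathbf 1_\cc$ and the stresses $S_\alpha$ of the $N$ actuators placed in $\cc$. Then $M^{\rm osc}=\sum_W\sum_\cc M_\cc$. The field $M_\cc$ is supported in $\cc$. By \eqref{acteq}, \eqref{act1}, \eqref{cap} and \eqref{amp},
\[
\int M_\cc=0,\qquad\int|M_\cc|\lesssim\mu^{-5}\sigma s^{-2}|\cc| .
\]
Fix $P=(x,t)$.

\emph{Cells with $d(P,\cc)\ge2hs$.} If $t$ lies outside the closed time interval of $\cc$, we use the zero mean and the derivative bounds in \eqref{oseen}. Otherwise we use only the size of the kernel. For a given $W$, these cells contribute at most
\[
C\mu^{-5}\sigma s^{-2}\int_W\Big(\frac{hs}{(hs+d(P,P'))^5}+\frac{\mathbf 1_{\{|t-t'|\le(hs)^2\}}}{(hs+d(P,P'))^4}\Big)\dd P'
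\lesssim\mu^{-5}\sigma h\log\tfrac1h\;\phi_W(P).
\]
This is at most $\mu\delta\phi_W(P)$.

\emph{Cells with $d(P,\cc)<2hs$.} Each $W$ has $O(1)$ such cells, and they lie in $B(P,3hs)$. If there is one, then $\phi_W(P)\gtrsim1/s$. By \eqref{act1} and \eqref{conv}, $\II|S_\alpha|\lesssim\mu\psi_\alpha$. So the actuators in these cells contribute at most
\[
C\mu\big(\omega_W(P)+\mu^{-6}\sigma h/s\big)\lesssim\mu\,(\omega_W+\delta\phi_W)(P).
\]
The stress $M_0$ contributes $O(\sigma_0h_{W_0})=O(\mu_0\delta_0)$. By \eqref{MW}, the other stresses $M_W$ together contribute at most $C\,\II(f_P\Phi)(P)$. This is $O(\mu_0^2\Phi(P))$ by Lemmas \ref{l:3G} and \ref{l:small}.

Summing over $W$ completes the proof.
\end{proof}

\subsection{Estimates for the errors of the actuators}
\begin{prop}\label{p:err}
$|\KK M^{\rm err}|\lesssim\mu_0\Phi$.
\end{prop}
\begin{proof}
Let $\alpha$ have size $\ell$. The ball $B_\alpha$ lies in one cube of each actuator from which $\alpha$ descends. These cubes have distinct dyadic sides, all at least $\ell^{1/\beta}$. By \eqref{act2} and $\|U\|_{L^\infty}\le\ell_0^{-\gamma}$, we get $|U_\alpha|\lesssim\ell^{-(1+6\gamma)/\beta}$ on $B_\alpha$. Moreover $\rho_\alpha\le2\ell$ there, and \eqref{par} gives $(1+6\gamma)(1+\frac1\beta)\le2-\theta-\theta^2$. Hence
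\[
|E_\alpha|+|Q(Y_\alpha,U_\alpha)|\lesssim\rho_\alpha^{-2+\theta+\theta^2}\mathbf 1_{B_\alpha}.
\]
We apply $\II$ and use \eqref{conv}. A cube $W$ of $\alpha$ contributes $O(s_W^{\theta^2}\delta_W\phi_W)$. Almost everywhere on the rest of $B_\alpha$ we have $\rho_\alpha\ge\ell^{1+2\gamma}$, so that part contributes $O(\ell^{\theta+\theta^2-4\gamma}\phi_\alpha)$. By \eqref{top}, this is $O(\ell^{\theta^2-11\gamma}\delta_W\phi_W)$ for a largest cube $W$ of $\alpha$. Summing over $\alpha$ gives the bound $C\ell_0^{\theta^2/2}\Phi\le C\mu_0\Phi$.
\end{proof}

\section{Verification of Proposition \ref{p:main}}\label{s:ver}
By Proposition \ref{p:X}, $\Phi\in L^2(\Omega)$. So $\mathcal C=\{w:|w|\le\Phi\text{ a.e.}\}$ is a closed, bounded and convex subset of $L^2(\Omega)$. For $w\in\mathcal C$ define
\[
\mathcal Tw=-\KK(M^{\rm lin}+M^{\rm osc}+M^{\rm err}).
\]
Propositions \ref{p:lin}, \ref{p:osc} and \ref{p:err} give $|\mathcal Tw|\le C(c_0+\mu_0)\Phi$. We fix $c_0$ and $\ell_*$ so small that $\mathcal T$ maps $\mathcal C$ into itself.

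Suppose that $w_j\to w$ in $\mathcal C$. By \eqref{amp} and induction on the generation, every amplitude converges. By dominated convergence, the three stresses converge in $L^1(\Omega)$. The operator $\KK$ is a convolution with an integrable kernel on a bounded domain, so it is compact on $L^1(\Omega)$. On $\mathcal C$ the topologies of $L^1$ and $L^2$ agree. Thus $\mathcal T$ is continuous and has relatively compact range, and Schauder's theorem gives a fixed point $w$.

This $w$ is divergence-free and has zero initial value, and $Y$ vanishes near $t=0$. By \eqref{total}, $z=U+Y+w$ is a weak solution of \eqref{els} with $z(0)=U(0)$. Proposition \ref{p:X} gives
\[
\|z-U\|_X\lesssim\delta_0+\Gamma\ell_0^\theta<\infty .
\]
If $\sigma_0=\ell_0$, then $\Gamma=1$ and $\delta_0\le\ell_0$, so $\|z-U\|_X\le\ell_0^\gamma$.

Finally let $t\ge\frac32\tau$. There $Y$ and all the $\omega_W$ vanish, and $\phi_W\lesssim\tau^{-2}s_W^3$. By Lemma \ref{l:count}(b) and $\tau\ge\mu_0^{1/2}$,
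\[
|z-U|\le\Phi\lesssim\tau^{-2}\delta_0\le\sigma_0\mu_0^2 .
\]
This implies \eqref{late}, and Proposition \ref{p:main} is proved.\qed

\section{Appendix}
\subsection{Kernel estimates}
For $0<t\le1$, the kernel $\mathsf K$ of $e^{t\Delta}\PP\div$ on $\T^3$ satisfies
\begin{equation}\label{oseen}
|\partial_t^i\nabla^j\mathsf K(x,t)|\lesssim_{i,j}(|x|+\sqrt t)^{-4-2i-j}.
\end{equation}
This follows by periodising the classical bounds for the Oseen kernel \cite{LR}.

Let $\phi=R^3(R+d(\cdot,P_0))^{-4}$. A ball of radius $D$ has measure $O(D^5)$, so integration over dyadic shells gives
\begin{equation}\label{conv}
\int_{B(P_0,R)}\frac{\dd P'}{d(P,P')^4}\lesssim R^2\phi(P),\qquad\int_\Omega\frac{\phi(P')}{d(P,P')^4}\dd P'\lesssim\frac{R^3}{(R+d(P,P_0))^3}.
\end{equation}
We also use the following form of the 3G inequality of potential theory \cite{CZ}:
\begin{equation}\label{3G}
\int_\Omega d(P,P')^{-4}|f(P')|\phi(P')\dd P'\lesssim\kk(f)\phi(P).
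\end{equation}
To prove it, let $D=R+d(P,P_0)$. Where $d(P,P')\le D/2$ we have $\phi(P')\le16\phi(P)$. Elsewhere, $d(P,P')^{-4}\phi(P')\le16\phi(P)\,d(P',P_0)^{-4}$. Each region therefore contributes at most $16\kk(f)\phi(P)$.

\subsection{A geometric lemma}
\begin{lem}\label{l:span}
Let $n\ge1$. There are fields $u^-$ and $u^+[a]$ on $\R^3$ of the form $\sum_{i\ne k}D_{ik}\partial_1^nH^\pm_{ik}$ such that
\[
\mathsf B(u^-,u^+[a]):=\int_0^\infty\!\!\int_{\R^3}e^{t\Delta}u^-\otimes e^{t\Delta}u^+[a]\dd x\dd t=a\qquad\text{for all }a\in\R^{3\times3}.
\]
The potentials $H^\pm_{ik}$ are smooth, and the $H^+_{ik}$ are linear in $a$. The $H^+_{ik}$ and the $H^-_{ik}$ are supported in two fixed compact sets at distance at least $1$ from each other.
\end{lem}
\begin{proof}
We have $\mathsf B(u,w)=\frac12\iint\mathsf N(x-x')u(x)\otimes w(x')\dd x\dd x'$, where $\mathsf N$ is the Newtonian kernel. We claim that the matrices $\mathsf B(D_{ik}\partial_1^nH,D_{jl}\partial_1^n\tilde H)$, with $H,\tilde H\in C_c^\infty$ of disjoint supports, span $\R^{3\times3}$.

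Suppose that a real matrix $A$ is orthogonal to all of them. Then $\mathsf P(\nabla)\mathsf N=0$ away from the origin, where
\[
\mathsf P(\xi)=\xi_1^{2n}\xi_k^2\xi_l^2\,(\xi\times\ee_i)\cdot A(\xi\times\ee_j).
\]
So $\mathsf P(\nabla)\mathsf N$ is a combination of derivatives of the Dirac mass. Applying $\Delta$, we see that the irreducible polynomial $\xi\cdot\xi$ divides $\mathsf P$. Hence $(\xi\times\ee_i)\cdot A(\xi\times\ee_j)=0$ for all $i,j$ and all $\xi\in\mathbb C^3$ with $\xi\cdot\xi=0$. For $\xi=(1,\mathrm i,0)$ we have $\xi\times\ee_2=\ee_3$ and $\xi\times\ee_3=\mathrm i\xi$. So the third row and the third column of $A$ vanish. Permuting the coordinates gives $A=0$, which proves the claim.

Choose nine such pairs $(u_m,w_m)$ for which the matrices $\mathsf B(u_m,w_m)$ form a basis. Translate the pairs far away from each other and let $u^-=\sum_mu_m$. The cross terms tend to zero with the distance, so the matrices $\mathsf B(u^-,w_m)$ still form a basis. A dilation preserves this property and makes the distance between the supports at least $1$. We let $u^+[a]$ be the appropriate linear combination of the $w_m$.
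\end{proof}

\subsection{Inverse divergence}
For a mean-free and divergence-free pair $f=(f^+,f^-)$ on $\T^3$, put
\begin{equation}\label{R}
(\mathcal Rf)_{ji}=\partial_j\Delta^{-1}f^+_i+\partial_i\Delta^{-1}f^-_j .
\end{equation}
Then $\DD\mathcal Rf=f$. Since $\nabla\Delta^{-1}$ has an integrable kernel, $\mathcal R$ is bounded on $L^\infty$.

\end{document}
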